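\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cP}{\mathcal P}
\newcommand{\ip}[1]{\langle#1\rangle}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[Linear groups and cube complexes]{Linear groups with no coarse embedding into a CAT(0) cube complex}
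\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the groups $\SL_m(\Z[x,y,z])$, $m\geq 3$, and a finitely generated solvable group of $4\times 4$ matrices do not coarsely embed into any CAT(0) cube complex, of finite or infinite dimension, with its edge metric. Hence a group that coarsely embeds into Hilbert space need not do so by means of walls, even if it is amenable, linear and of finite decomposition complexity.
\end{abstract}

\maketitle

\section{Introduction}

A standard way to embed a group coarsely into Hilbert space is to find a system of walls on it and to count the walls that separate two points. By the work of Sageev, Chatterji--Niblo and Nica (\cite{Sag,CN,Ni}), this amounts to embedding the group coarsely into a CAT(0) cube complex with its edge metric. When the complex is allowed to be infinite dimensional, the method has a very wide range. It applies to Thompson's groups (\cite{Fa}) and to iterated wreath products of cyclic or free groups (\cite{CSV}). It also produced the first Hilbert embeddable spaces of bounded geometry, and the first Hilbert embeddable groups, without property A (\cite{AGS,Os}).

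Every coarse embedding into Hilbert space gives one into $L^1$, and hence a \emph{measured} system of walls. It is therefore natural to ask whether genuine walls can always be found: does every finitely generated group that coarsely embeds into Hilbert space also coarsely embed into a CAT(0) cube complex? The two main test cases are amenable groups and linear groups, the latter being Hilbert embeddable by a theorem of Guentner, Higson and Weinberger (\cite{GHW}).

The equivariant version of the question has a negative answer. Haglund showed that a distorted cyclic subgroup rules out a proper action on a CAT(0) cube complex (\cite{Ha}), and property (T) forces bounded orbits (\cite{NR}); see \cite{Co} for a survey. These obstructions disappear when equivariance is dropped. Indeed, Dranishnikov proved that every finitely generated group of finite asymptotic dimension coarsely embeds into a finite product of trees (\cite{Dr}). This covers the Heisenberg group and $\SL_m(\Z)$. By a theorem of Guentner, Tessera and Yu it also covers all finitely generated linear groups in positive characteristic (\cite{GTY}). In characteristic zero the same authors proved that linear groups have finite decomposition complexity, a transfinite substitute for finite asymptotic dimension. We know of no printed source that poses the coarse question formally, and of none that answers it. We answer it in the negative, for amenable groups and for linear groups at once.

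\begin{thm}\label{thm:main}
Let $G$ be one of the following finitely generated groups:
\begin{enumerate}
\item[(a)] the subgroup $\Gamma$ of $\GL_4(\Z[x_1^{\pm1},x_2^{\pm1},x_3^{\pm1}])$ generated by the elementary matrices $e_{12}(1)$, $e_{23}(1)$, $e_{34}(1)$ together with
$$
\diag(x_1,1,1,1),\quad \diag(x_2,x_2,1,1),\quad \diag(x_3,x_3,x_3,1);
$$
\item[(b)] $\SL_m(\Z[x_1,x_2,x_3])$, where $m\geq 3$.
\end{enumerate}
Then $G$ does not coarsely embed into any CAT(0) cube complex with its edge metric.
\end{thm}

No assumption is made on the dimension or the local finiteness of the complex, or on the compression of the embedding. The group $\Gamma$ is an extension of a group of unitriangular $4\times4$ matrices by $\Z^3$, so it is torsion-free and solvable of derived length three.

Since these groups coarsely embed into $L^1$, no inequality that holds for all $L^1$-valued maps can prove Theorem \ref{thm:main}. Our obstruction is of a different kind. We average a map into a cube over Gaussian measures and show that the average stays close to a skeleton whose dimension is too small. The conclusion then comes from Lebesgue's covering theorem.

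The next corollary lists some consequences. Part (1) says that Dranishnikov's theorem does not extend to finite decomposition complexity, even if infinitely many trees are allowed. Part (3) should be compared with the standard Cayley graph of $\Z^d$, which has infinitely many partitions into boxes of bounded size such that no edge is cut twice.

\begin{cor}\label{cor:main}
Let $G$ be as in Theorem \ref{thm:main}. Then $G$ has finite decomposition complexity and coarsely embeds into Hilbert space, but the following hold.
\begin{enumerate}
\item[(1)] $G$ does not coarsely embed into any restricted product of pointed simplicial trees with the $\ell^1$-metric.
\item[(2)] $G$ does not coarsely embed into any finitely generated group that acts metrically properly on a CAT(0) cube complex. Examples are Thompson's groups $F$, $T$, $V$ and the iterated wreath products of $\Z$.
\item[(3)] Let $\cP_1,\cP_2,\dots$ be partitions of $G$, each into sets of uniformly bounded diameter. Then for every $N\in\N$, some edge of the Cayley graph is cut by at least $N$ of them.
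\end{enumerate}
\end{cor}

\section{Preliminaries and Overview}

This section fixes the terminology, replaces cube complexes by Hamming cubes, and outlines the proof.

Finitely generated groups carry left invariant word metrics. A CAT(0) cube complex is always regarded as the set of its vertices, with the path metric of the $1$-skeleton. Equivalently, it is a median graph (\cite{Ch}). We write $|\cdot|$ and $|\cdot|_1$ for the Euclidean norm and the $\ell^1$-norm on $\R^n$.

\begin{defn}
A map $\Theta:X\to Y$ between metric spaces is \emph{uniformly proper} if for every $R$ there is $B$ such that $d(\Theta(x),\Theta(x'))\leq R$ implies $d(x,x')\leq B$. When $X$ is a finitely generated group, $\Theta$ is a \emph{coarse embedding} if it is Lipschitz and uniformly proper.
\end{defn}

For a set $I$, the \emph{Hamming cube} $Q(I)$ is the set of finitely supported functions $I\to\{0,1\}$, with the metric of $\ell^1(I)$. We shall often use the identity
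\begin{equation}\label{eq:l1l2}
\|u-v\|_1=\|u-v\|_2^2\qquad(u,v\in Q(I)).
\end{equation}

\begin{prop}\label{prop:hamming}
Every CAT(0) cube complex embeds isometrically into a Hamming cube, and every Hamming cube is a CAT(0) cube complex.
\end{prop}
\begin{proof}
The distance between two vertices is the number of hyperplanes that separate them (\cite{Sag}). Let $I$ be the set of hyperplanes, and send a vertex to the indicator function of the set of hyperplanes that separate it from a base vertex. This map is isometric. Conversely, $Q(I)$ is a median graph, the median being the coordinatewise majority.
\end{proof}

Most of our work concerns $\Z^n$ with generating sets of the following kind.

\begin{defn}\label{defn:spread}
Let $\lambda>0$. A probability measure $\nu$ on $\{-1,0,1\}^n$ is \emph{$\lambda$-spread} if its support contains the standard basis of $\Z^n$ and
$$
\sum_s\nu(s)\,|e^{i\ip{\theta,s}}-1|^2\geq\lambda\min\{1,|\theta|^2\}\qquad(\theta\in[-\pi,\pi]^n).
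$$
A map $F:\Z^n\to Q(I)$ has \emph{$\nu$-stretch at most $L$} if
$$
\|F(z+s)-F(z)\|_1\leq L\qquad(z\in\Z^n,\ s\in\supp\nu).
$$
\end{defn}

Because the support contains the standard basis, such a map satisfies
\begin{equation}\label{eq:crude}
\|F(z)-F(z')\|_1\leq L\,|z-z'|_1\qquad(z,z'\in\Z^n).
\end{equation}

\begin{example}
The uniform measure on the standard basis is $\lambda$-spread only for $\lambda$ of order at most $1/n$. For this measure, the coordinate hyperplanes give a uniformly proper map of stretch one. We shall be interested in measures for which $\lambda$ does not depend on $n$. They are integer analogues of good linear codes. Codes were combined with Fourier analysis in the non-embedding theorems of Khot and Naor (\cite{KN}) and of Austin (\cite{Au}), which bound distortion and compression in Lebesgue spaces.
\end{example}

The proof of Theorem \ref{thm:main} compares two bounds. Put $n=a^3$. Both groups contain a copy of $\Z^n=\Z^a\otimes\Z^a\otimes\Z^a$ in which every tensor $u\otimes v\otimes w$ with $u,v,w\in\{-1,0,1\}^a$ has word length $O(a)$, because commutators of elementary matrices multiply polynomials. A coarse embedding therefore has stretch $O(n^{1/3})$ along these tensors. In Section 3 we show that they carry a spread measure. In Sections 4 and 5 we show that a uniformly proper map has stretch at least $n^{1/2-o(1)}$ with respect to any spread measure.

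For the lower bound, let $F$ have stretch at most $L$, and let $\Phi(c)$ be the mean of $F$ under a Gaussian measure with centre $c\in\R^n$ and width $\sigma$ slightly larger than $\sqrt n$. Section 4 proves that the variance of $F$ under this measure is $O(\sigma L)$. The variance equals $\sum_i\Phi_i(c)(1-\Phi_i(c))$, so all but $O(\sigma L)$ coordinates of $\Phi(c)$ are close to $0$ or $1$. In Section 5 we round these coordinates. The result is a continuous map with bounded fibres from $\R^n$ to a complex of dimension $O(\sigma L)$, and this forces $n=O(\sigma L)$.

The main difficulty is that the variance bound is needed for \emph{every} centre $c$, while Fourier analysis only gives averages over $\Z^n$. We localize by multiplying by a Gaussian. For first differences the resulting error is too large, but it improves with the order of the differences. Since $F$ takes only the values $0$ and $1$, its first differences are dominated by differences of a suitable high order (Lemma \ref{lem:boolean}), and this closes the estimate.

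\section{Tensors of rank one}

Let $a\in\N$, and identify $\Z^a\otimes\Z^a\otimes\Z^a$ with $\Z^{a^3}$. Let $\nu_a$ be the law of $u\otimes v\otimes w$, where $u,v,w$ are independent and uniformly distributed in $\{-1,0,1\}^a$. The purpose of this section is to prove the following.

\begin{prop}\label{prop:spread}
There is $\lambda>0$ such that $\nu_a$ is $\lambda$-spread for every $a\in\N$.
\end{prop}

We treat one tensor factor at a time. Let $\T=\R/2\pi\Z$. For a finite set $J$ and $y\in\T^J$, let $N(y)$ be the minimum of $1$ and the Euclidean distance from $y$ to $0$. The function $N$ is symmetric and subadditive.

\begin{lem}\label{lem:onefactor}
Let $y_1,\dots,y_a\in\T^J$, and let $u$ be uniformly distributed in $\{-1,0,1\}^a$. Then
$$
\E\,N\Big(\sum_{j=1}^a u_jy_j\Big)^2\geq\frac1{180}\min\Big\{1,\sum_{j=1}^aN(y_j)^2\Big\}.
$$
\end{lem}
\begin{proof}
Put $Y=\sum_ju_jy_j$. Let $u'$ be an independent copy of $u$, and put $b_j=u_j-u_j'$. For $K\subseteq\{1,\dots,a\}$, the sum $Y_K=\sum_{j\in K}b_jy_j$ is the difference of $Y$ and another random element with the same law. Hence
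\begin{equation}\label{eq:resample}
\E\,N(Y)^2\geq\tfrac14\,\E\,N(Y_K)^2.
\end{equation}
The $b_j$ are independent and symmetric, with $\PP(|b_j|=1)=4/9$, $\E b_j^2=4/3$ and $\E b_j^4=4$.

If $N(y_j)^2\geq1/20$ for some $j$, then \eqref{eq:resample} with $K=\{j\}$ gives $\E N(Y)^2\geq1/180$.

Otherwise we can choose $K$ so that $S=\sum_{j\in K}N(y_j)^2$ satisfies
$$
\min\Big\{\frac1{20},\sum_{j=1}^aN(y_j)^2\Big\}\leq S\leq\frac1{10}.
$$
Lift each $y_j$ to $\tilde y_j\in\R^J$ with $|\tilde y_j|=N(y_j)$, and put $\tilde Y=\sum_{j\in K}b_j\tilde y_j$. Then $\E|\tilde Y|^2=\frac43S$. Summing over indices in $K$, we also have
$$
\E|\tilde Y|^4=4\sum_j|\tilde y_j|^4+\frac{16}9\sum_{j\neq l}\big(|\tilde y_j|^2|\tilde y_l|^2+2\ip{\tilde y_j,\tilde y_l}^2\big)\leq\frac{16}3S^2.
$$
The inequality $N(Y_K)^2\geq|\tilde Y|^2-|\tilde Y|^4$ holds pointwise: if $|\tilde Y|\leq1$ then $N(Y_K)=|\tilde Y|$, and otherwise the right side is negative. Therefore
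$$
\E\,N(Y_K)^2\geq\tfrac43S(1-4S)\geq\tfrac45S.
$$
By \eqref{eq:resample} we get $\E N(Y)^2\geq S/5$, which is enough.
\end{proof}

\begin{proof} (of Proposition \ref{prop:spread})
The measure $\nu_a$ is supported in $\{-1,0,1\}^{a^3}$, and its support contains the standard basis. If $y\in\T^{\{1,\dots,a\}\times J}$ has rows $y_1,\dots,y_a\in\T^J$, then $N(y)^2=\min\{1,\sum_jN(y_j)^2\}$. So Lemma \ref{lem:onefactor} says that contracting one index with a random vector reduces the mean of $N^2$ by a factor of at most $180$.

Let $\theta\in[-\pi,\pi]^{a^3}$. Contracting its three indices with $u$, $v$ and $w$ in turn, we obtain
$$
\E\,N(\ip{\theta,u\otimes v\otimes w})^2\geq180^{-3}N(\theta)^2=180^{-3}\min\{1,|\theta|^2\}.
$$
Since $|e^{it}-1|\geq N(t)/2$ for $t\in\T$, we may take $\lambda=180^{-3}/4$.
\end{proof}

\section{A variance estimate for maps into the Hamming cube}

For $x\in\R^n$, let $[x]$ be the point of $\Z^n$ with $x-[x]\in[-\frac12,\frac12)^n$. We abbreviate $F([x])$ to $F[x]$. The following estimate is the core of the paper.

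\begin{thm}\label{thm:variance}
Let $\lambda>0$ and $\frac12<\alpha<1$. There is a constant $C$ such that for every sufficiently large $n$ there is $\sigma>0$ with the following property. Let $\nu$ be a $\lambda$-spread measure on $\{-1,0,1\}^n$, let $L>0$, and let $F:\Z^n\to Q(I)$ have $\nu$-stretch at most $L$. Let $M$ be a Gaussian vector in $\R^n$ with arbitrary mean $c$ and with covariance $\sigma^2$ times the identity. Then
$$
\E\,\big\|F[M]-\E F[M]\big\|_2^2\leq Cn^\alpha L.
$$
\end{thm}

We first fix the notation for the whole section. Choose a prime $p$ such that $k=p-1$ satisfies $k(2\alpha-1)>\alpha$. The letter $C$ denotes constants that depend only on $\lambda$ and $\alpha$, and $n$ is always assumed to be large in terms of $\lambda$ and $\alpha$. Put
$$
T=\lceil n^\alpha\rceil,\qquad\sigma=\cot\frac{\pi}{4T},\qquad\eta=\frac{\sqrt n\,\log n}{\sigma}.
$$
Then $n^\alpha\leq T\leq\sigma\leq 4n^\alpha$. By the choice of $k$,
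\begin{equation}\label{eq:eta}
\eta\to0\quad\text{and}\quad\eta^{2k}\sigma\to0\qquad(n\to\infty).
\end{equation}

Let
$$
\varphi(x)=(2\pi\sigma^2)^{-n/4}\exp\big(-|x-c|^2/4\sigma^2\big),
$$
so that $\varphi^2$ is the density of $M$. By Poisson summation,
$$
\sum_{z\in\Z^n}\varphi(z)^2\leq\Big(1+2\sum_{j\geq1}e^{-2\pi^2\sigma^2j^2}\Big)^n\leq2,
$$
whatever the centre $c$ is. Completing the square, we deduce that
\begin{equation}\label{eq:subgaussian}
\sum_{z\in\Z^n}\varphi(z)^2e^{\ip{z-c,y}}\leq2e^{\sigma^2|y|^2/2}\qquad(y\in\R^n).
\end{equation}

We write $\partial_vg(z)=g(z+v)-g(z)$. For $g:\Z^n\to\ell^2(I)$ we put $\|g\|^2=\sum_z\|g(z)\|_2^2$. Let
$$
f=F-\E F[M],\qquad h(z)=n(n+|z-c|).
$$
By Jensen's inequality, \eqref{eq:l1l2} and \eqref{eq:crude}, we have $\|f(z)\|_2^2\leq L\,\E|z-[M]|_1$ and $\|\partial_vF(z)\|_2^2\leq L|v|_1$. Hence
\begin{equation}\label{eq:tame}
\|f(z)\|_2^2\leq5Lh(z),\qquad\|\partial_vF(z)\|_2^2\leq3Lh(z)
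\end{equation}
for all $z,v\in\Z^n$ with $|v|\leq3\sqrt n$.

Finally, let $r$ be uniformly distributed in $[-\frac12,\frac12)^n$, let $\xi$ be an independent standard Gaussian vector, and put $\zeta=[r+\xi]$. The coordinates of $\zeta$ are independent and symmetric. Their common law does not depend on $n$ and has finite moments. We shall compare the quantities
\begin{gather*}
V=\E\|f[M]\|_2^2,\qquad W=\|\varphi f\|^2,\\
\cD(v)=\|\varphi\,\partial_vF\|^2,\qquad\cE=\E\big(\cD(\zeta)\,1_{\{|\zeta|\leq3\sqrt n\}}\big).
\end{gather*}
All of them are finite, and our goal is to show that $V\leq C\sigma L$.

The first lemma says that $\varphi$ varies slowly at scale $\sqrt n$, outside a negligible set.

\begin{lem}\label{lem:weight}
Let $0\leq j\leq k$, and let $v_1,\dots,v_j,w\in\R^n$ satisfy $|v_i|\leq3\sqrt n$ and $|w|\leq3k\sqrt n$. If $g:\Z^n\to\R$ satisfies $0\leq g\leq Bh$ for some $B>0$, then
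$$
\sum_z|\partial_{v_1}\cdots\partial_{v_j}\varphi(z+w)|^2g(z)\leq C\eta^{2j}\sum_z\varphi(z)^2g(z)+B.
$$
\end{lem}
\begin{proof}
Put $\delta=\sqrt n/\sigma\leq1$ and
$$
Y(z)=1+\max\Big\{\frac{|\ip{z-c,v}|}{\sigma\sqrt n}:v\in\{v_1,\dots,v_j,w\}\Big\}.
$$
Fix $z$. For $t\in[0,1]^j$ and $y=w+\sum_it_iv_i$ we have $\varphi(z+y)=\varphi(z)e^{-P(t)}$, where
$$
P(t)=\frac{\ip{z-c,y}}{2\sigma^2}+\frac{|y|^2}{4\sigma^2}.
$$
On $[0,1]^j$, the polynomial $P$ and its first partial derivatives are bounded by $C\delta Y(z)$. Its second partial derivatives are bounded by $C\delta^2$, and the higher ones vanish. Integrating $\partial^je^{-P}/\partial t_1\cdots\partial t_j$ over $[0,1]^j$, we get
$$
|\partial_{v_1}\cdots\partial_{v_j}\varphi(z+w)|^2\leq C(\delta Y(z))^{2j}e^{C\delta Y(z)}\varphi(z)^2.
$$
Where $Y(z)\leq\log n$, the right side is at most $C\eta^{2j}\varphi(z)^2$. This gives the first term of the bound.

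For all $z$, the right side is at most $Ce^{C_1Y(z)}\varphi(z)^2$, for some constant $C_1$. By the Cauchy--Schwarz inequality, the points with $Y(z)>\log n$ therefore contribute at most
$$
CB\Big(\sum_z\varphi(z)^2h(z)^2\Big)^{1/2}\Big(n^{-7}\sum_z\varphi(z)^2e^{(2C_1+7)Y(z)}\Big)^{1/2}.
$$
Apply \eqref{eq:subgaussian} with $y$ equal to $\pm1/\sigma$ times a basis vector. This gives $\sum_z\varphi(z)^2|z-c|^2\leq Cn\sigma^2$, so the first sum is at most $Cn^5$. Next apply it with $y=\pm(2C_1+7)v/(\sigma\sqrt n)$, where $v\in\{v_1,\dots,v_j,w\}$. This shows that the second sum is at most $C$. The contribution is thus at most $CB/n\leq B$.
\end{proof}

Next we bound the variance by the effect of a unit Gaussian step. The proof uses the rotation argument of Maurey and Pisier (\cite{Pi}), in the discrete form used by Kindler, Kirshner and O'Donnell (\cite{KKO}). Since we can apply the triangle inequality in $\ell^1$, the loss is $\sigma$ and not $\sigma^2$.

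\begin{lem}\label{lem:rotation}
We have $W\leq2V$ and $V\leq C\sigma(\cE+L)$.
\end{lem}
\begin{proof}
By Jensen's inequality,
$$
\PP([M]=z)=\varphi(z)^2\,\E\exp\Big(-\frac{\ip{z-c,r}}{\sigma^2}-\frac{|r|^2}{2\sigma^2}\Big)\geq\varphi(z)^2e^{-n/8\sigma^2}.
$$
The right side is at least $\frac12\varphi(z)^2$, so $W\leq2V$.

Take $\xi$ independent of $M$, and put $\Delta=\E\|F[M+\xi]-F[M]\|_1$. Let $\beta=\pi/4T$ and $\tau=(\sigma^2+1)^{1/2}$, so that $\tau\cos\beta=\sigma$ and $\tau\sin\beta=1$. Let $\gamma,\gamma'$ be independent standard Gaussian vectors, and define
$$
X_j=c+\tau\big(\cos(2j\beta)\gamma+\sin(2j\beta)\gamma'\big)\qquad(0\leq j\leq T).
$$
The vectors $\frac12(X_j+X_{j+1})$ and $\frac12(X_{j+1}-X_j)$ are independent, and they have the laws of $M$ and $\xi$. So $(X_j,X_{j+1})$ has the law of $(M-\xi,M+\xi)$, and
$$
\E\|F[X_j]-F[X_{j+1}]\|_1\leq2\Delta.
$$
Moreover $X_0$ and $X_T$ are independent copies of $M+\xi$. If $M'$ is an independent copy of $M$, then \eqref{eq:l1l2} and the triangle inequality give
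$$
2V=\E\|F[M]-F[M']\|_1\leq2\Delta+2T\Delta\leq4\sigma\Delta.
$$

It remains to show that $\Delta\leq C(\cE+L)$. Splitting $M$ into $[M]$ and a remainder, we have
$$
\Delta=\E\sum_z\varphi(z+r)^2\|\partial_\zeta F(z)\|_2^2.
$$
When $|\zeta|\leq3\sqrt n$, the sum is at most $C\cD(\zeta)+3L$, by \eqref{eq:tame} and Lemma \ref{lem:weight} with $j=0$ and $w=r$. In all cases the sum is at most $2L|\zeta|_1$. The event $|\zeta|>3\sqrt n$ implies $|\xi|>2\sqrt n$, so it has probability at most $e^{-n/2}$. Since $\E|\zeta|_1^2\leq Cn^2$, this event contributes at most $L$ to $\Delta$.
\end{proof}

To estimate $\cE$ we pass to differences of order $k$. The arithmetic observation that allows this appears in the work of von zur Gathen and Roche on polynomials with two values (\cite{GR}).

\begin{lem}\label{lem:boolean}
For all $z,v\in\Z^n$ we have $\|\partial_vF(z)\|_2\leq\|\partial_v^kF(z)\|_2$.
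\end{lem}
\begin{proof}
Let $F_i$ be a coordinate of $F$. Since $k=p-1$, we have $\binom kj\equiv(-1)^j$ modulo $p$. Therefore
\begin{align*}
\partial_v^kF_i(z)&=\sum_{j=0}^k(-1)^{k-j}\binom kjF_i(z+jv)\\
&\equiv(-1)^k\sum_{j=0}^{p-1}F_i(z+jv)\pmod p.
\end{align*}
If $F_i(z)\neq F_i(z+v)$, the last sum lies between $1$ and $p-1$. So $\partial_v^kF_i(z)$ is a non-zero integer, and $|\partial_v^kF_i(z)|\geq1=|\partial_vF_i(z)|$.
\end{proof}

The Fourier condition in Definition \ref{defn:spread} is used only in the next lemma.

\begin{lem}\label{lem:fourier}
Let $s_1,\dots,s_k$ be independent with law $\nu$. If $g:\Z^n\to\ell^2(I)$ satisfies $\|g\|<\infty$, then
$$
\E\|\partial_\zeta^kg\|^2\leq C\,\E\|\partial_{s_1}\cdots\partial_{s_k}g\|^2.
$$
\end{lem}
\begin{proof}
Let $\theta\in[-\pi,\pi]^n$. In the expansion of $\E\ip{\theta,\zeta}^{2k}$, only the monomials with all exponents even survive. Hence $\E\ip{\theta,\zeta}^{2k}\leq C|\theta|^{2k}$. It follows that
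$$
\E|e^{i\ip{\theta,\zeta}}-1|^{2k}\leq C\min\{1,|\theta|^2\}^k\leq C\lambda^{-k}\,\E\prod_{j=1}^k|e^{i\ip{\theta,s_j}}-1|^2.
$$
Now apply Plancherel's theorem to each coordinate of $g$.
\end{proof}

We shall apply this with $g=\varphi f$. The last lemma measures the cost of moving $\varphi$ past the differences. The large quantity $W$ enters only with the factor $\eta^{2k}$.

\begin{lem}\label{lem:leibniz}
If $v_1,\dots,v_k\in\Z^n$ have norm at most $3\sqrt n$, then
$$
\|\partial_{v_1}\cdots\partial_{v_k}(\varphi f)-\varphi\,\partial_{v_1}\cdots\partial_{v_k}F\|^2\leq C\Big(\eta^2\sum_{i=1}^k\cD(v_i)+\eta^{2k}W+L\Big).
$$
\end{lem}
\begin{proof}
For $J\subseteq\{1,\dots,k\}$, write $\partial_J=\prod_{i\in J}\partial_{v_i}$ and $v_J=\sum_{i\in J}v_i$. Iterating the identity
$$
\partial_v(\varphi f)(z)=\partial_v\varphi(z)\,f(z+v)+\varphi(z)\,\partial_vf(z),
$$
we obtain
$$
\partial_{v_1}\cdots\partial_{v_k}(\varphi f)=\sum_JR_J,\qquad R_J(z)=\partial_J\varphi(z)\,\partial_{J^c}f(z+v_J).
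$$
Here $R_\emptyset=\varphi\,\partial_{v_1}\cdots\partial_{v_k}F$, so we must estimate the other terms.

Let $J=\{1,\dots,k\}$. A change of variable, \eqref{eq:tame} and Lemma \ref{lem:weight} give
$$
\|R_J\|^2=\sum_z|\partial_J\varphi(z-v_J)|^2\|f(z)\|_2^2\leq C\eta^{2k}W+5L.
$$

Now let $J$ be non-empty and proper, and pick $i\notin J$. Then $\partial_{J^c}f(z+v_J)$ is a signed sum of the terms $\partial_{v_i}F(z+v_K)$, where $K$ runs over the sets that contain $J$ and omit $i$. In the same way,
\begin{align*}
\|R_J\|^2&\leq C\sum_K\sum_z|\partial_J\varphi(z-v_K)|^2\|\partial_{v_i}F(z)\|_2^2\\
&\leq C\big(\eta^{2|J|}\cD(v_i)+L\big).
\end{align*}
Since $\eta^{2|J|}\leq\eta^2$, the lemma follows.
\end{proof}

\begin{proof} (of Theorem \ref{thm:variance})
For $s\in\supp\nu$ we have $|s|\leq\sqrt n$, and $\|\partial_sF(z)\|_2^2\leq L$ for all $z$. Hence, for $s_1,\dots,s_k\in\supp\nu$, we have $\cD(s_i)\leq2L$ and $\|\varphi\,\partial_{s_1}\cdots\partial_{s_k}F\|^2\leq CL$. Lemma \ref{lem:leibniz} then gives
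$$
\|\partial_{s_1}\cdots\partial_{s_k}(\varphi f)\|^2\leq C(\eta^{2k}W+L).
$$
By Lemma \ref{lem:fourier},
\begin{equation}\label{eq:high}
\E\|\partial_\zeta^k(\varphi f)\|^2\leq C(\eta^{2k}W+L).
\end{equation}

When $|\zeta|\leq3\sqrt n$, Lemmas \ref{lem:boolean} and \ref{lem:leibniz} give
$$
\cD(\zeta)\leq\|\varphi\,\partial_\zeta^kF\|^2\leq2\|\partial_\zeta^k(\varphi f)\|^2+C\big(\eta^2\cD(\zeta)+\eta^{2k}W+L\big).
$$
Take the expectation over this event, and use \eqref{eq:high} and then Lemma \ref{lem:rotation}. We get
$$
\cE\leq C(\eta^2\cE+\eta^{2k}W+L)\leq C(\eta^2+\eta^{2k}\sigma)(\cE+L)+CL.
$$
By \eqref{eq:eta}, the coefficient of $\cE+L$ is at most $\frac12$ for large $n$. As $\cE$ is finite, it follows that $\cE\leq CL$. Lemma \ref{lem:rotation} now gives $V\leq C\sigma L\leq Cn^\alpha L$.
\end{proof}

\section{Covering dimension and stretch}

We now turn the variance estimate into a lower bound for the stretch of uniformly proper maps.

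\begin{thm}\label{thm:stretch}
Let $\lambda>0$ and $\frac12<\alpha<1$. There is $\kappa>0$ such that the following holds for all sufficiently large $n$. If $\nu$ is a $\lambda$-spread measure on $\{-1,0,1\}^n$, and $F:\Z^n\to Q(I)$ is uniformly proper with $\nu$-stretch at most $L$, then
$$
L\geq\kappa\,n^{1-\alpha}.
$$
\end{thm}

Lebesgue's covering theorem states that if no member of a finite open cover of an $n$-cube meets two opposite faces, then some point lies in $n+1$ members (\cite[Chapter IV]{HW}). We need the following well-known consequence.

\begin{lem}\label{lem:lebesgue}
Let $\Psi$ be a continuous map from $[0,\ell]^n$ to a finite cube complex of dimension $d$. If every fibre of $\Psi$ has diameter less than $\ell$, then $d\geq n$.
\end{lem}
\begin{proof}
The images of two opposite faces are disjoint compact sets. So every point of the complex has a neighbourhood whose preimage does not meet two opposite faces. Refine these neighbourhoods to a finite open cover of multiplicity at most $d+1$, and apply Lebesgue's theorem to its preimage.
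\end{proof}

\begin{proof} (of Theorem \ref{thm:stretch})
The map $F$ is not constant, so $L>0$. Let $C$ and $\sigma$ be given by Theorem \ref{thm:variance}, and put $A=Cn^\alpha L$. Let $\gamma$ be a standard Gaussian vector, and define
$$
\Phi(c)=\E F[c+\sigma\gamma]=\sum_z\PP([c+\sigma\gamma]=z)F(z)\qquad(c\in\R^n).
$$
By \eqref{eq:crude}, the series converges in $\ell^1(I)$ locally uniformly in $c$. So $\Phi:\R^n\to\ell^1(I)$ is continuous. Each $F_i[c+\sigma\gamma]$ is a Bernoulli variable with mean $\Phi_i(c)$. Hence Theorem \ref{thm:variance} says that
\begin{equation}\label{eq:defect}
\sum_{i\in I}\Phi_i(c)(1-\Phi_i(c))\leq A\qquad(c\in\R^n).
\end{equation}

Let $\psi:[0,1]\to[0,1]$ be $0$ on $[0,\frac13]$, $1$ on $[\frac23,1]$, and affine in between. Put $\Psi(c)=(\psi(\Phi_i(c)))_{i\in I}$. If $0<\Psi_i(c)<1$, then $\Phi_i(c)(1-\Phi_i(c))>\frac29$. By \eqref{eq:defect}, at most $\frac92A$ coordinates of $\Psi(c)$ lie strictly between $0$ and $1$.

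We claim that the fibres of $\Psi$ have uniformly bounded diameter. We have $|t-\psi(t)|\leq\frac32t(1-t)$ on $[0,1]$, and a Bernoulli variable with mean $t$ has mean absolute deviation $2t(1-t)$. So \eqref{eq:defect} gives
$$
\E\|F[c+\sigma\gamma]-\Psi(c)\|_1\leq4A.
$$
By Markov's inequality, this norm exceeds $12A$ with probability at most $\frac13$, and $|\gamma|$ exceeds $2\sqrt n$ with probability at most $\frac14$. Thus for each $c$ there is $z(c)\in\Z^n$ with
$$
\|F(z(c))-\Psi(c)\|_1\leq12A,\qquad|z(c)-c|\leq(2\sigma+1)\sqrt n.
$$
If $\Psi(c)=\Psi(c')$, then $\|F(z(c))-F(z(c'))\|_1\leq24A$. Since $F$ is uniformly proper, this bounds $|z(c)-z(c')|$, and hence $|c-c'|$, independently of $c$ and $c'$. The claim is proved.

Choose $\ell$ larger than this bound. The set $\Phi([0,\ell]^n)$ is compact in $\ell^1(I)$. So there is a finite set $I_0\subseteq I$ such that $\Phi_i\leq\frac13$ on $[0,\ell]^n$ for all $i\notin I_0$. Then $\Psi$ maps $[0,\ell]^n$ continuously into the union of the faces of $[0,1]^{I_0}$ of dimension at most $\frac92A$. Lemma \ref{lem:lebesgue} gives $n\leq\frac92A=\frac92Cn^\alpha L$.
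\end{proof}

\section{Elementary matrices and coarse embeddings}

It remains to find the tensors of rank one inside our groups, and to deduce the results stated in the introduction. For $i\neq j$, let $e_{ij}(f)$ be the elementary matrix with entry $f$ in position $(i,j)$. With $[g,h]=ghg^{-1}h^{-1}$, we have
$$
[e_{ij}(f),e_{jl}(f')]=e_{il}(ff')\qquad(i,j,l\text{ distinct}).
$$
By a theorem of Suslin (\cite{Su}), the group $\SL_m(\Z[x_1,x_2,x_3])$ is generated by elementary matrices when $m\geq3$. It is therefore generated by the finitely many matrices $e_{ij}(1)$ and $e_{ij}(x_l)$.

\begin{prop}\label{prop:words}
Let $G$ be as in Theorem \ref{thm:main}, with a word metric. There is a constant $C$ such that for every $a\in\N$ there is an injective homomorphism $\iota:\Z^{a^3}\to G$ for which $\iota(s)$ has word length at most $Ca$ whenever $s\in\supp\nu_a$.
\end{prop}
\begin{proof}
The statement does not depend on the generating set. We index the coordinates of $\Z^a$ by $0,\dots,a-1$.

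(a) Let $d_1,d_2,d_3$ be the three diagonal generators of $\Gamma$, in the order listed. Then $d_ie_{i,i+1}(f)d_i^{-1}=e_{i,i+1}(x_if)$. For $u\in\{-1,0,1\}^a$ put $f_u(x)=\sum_ju_jx^j$. We have
$$
e_{i,i+1}(f_u(x_i))=\big(e_{i,i+1}(u_0)d_i\big)\cdots\big(e_{i,i+1}(u_{a-1})d_i\big)\,d_i^{-a},
$$
so this element lies in $\Gamma$ and has length at most $3a$. Hence, for $u,v,w\in\{-1,0,1\}^a$, the element
\begin{multline*}
e_{14}\big(f_u(x_1)f_v(x_2)f_w(x_3)\big)\\
=\big[[e_{12}(f_u(x_1)),e_{23}(f_v(x_2))],e_{34}(f_w(x_3))\big]
\end{multline*}
lies in $\Gamma$ and has length at most $30a$. It is the image of $u\otimes v\otimes w$ under the injective homomorphism
$$
\iota(z)=e_{14}\Big(\sum_{i,j,l}z_{ijl}\,x_1^ix_2^jx_3^l\Big).
$$
These tensors generate $\Z^{a^3}$, so $\iota$ takes values in $\Gamma$.

(b) Define polynomials by $q_{-1}=0$, $q_0=1$ and $q_{j+1}(x)=xq_j(x)-q_{j-1}(x)$. Then $q_j$ is monic of degree $j$ for $j\geq0$. This time put $f_u=\sum_ju_jq_j$.

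Let $x$ be one of the three variables. Let $D\in G$ have upper left block $\left(\begin{smallmatrix}x&-1\\1&0\end{smallmatrix}\right)$ and agree with the identity elsewhere. Then
$$
D^je_{13}(1)D^{-j}=e_{13}(q_j(x))\,e_{23}(q_{j-1}(x))\qquad(j\geq0).
$$
So for $u\in\{-1,0,1\}^a$, the element
$$
t=\big(e_{13}(u_0)D\big)\cdots\big(e_{13}(u_{a-1})D\big)\,D^{-a}
$$
has length $O(a)$, and it equals $e_{13}(f_u(x))e_{23}(f')$ for some polynomial $f'$. It follows that $[e_{21}(1),t]=e_{23}(f_u(x))$. Conjugating by signed permutation matrices, we see that $e_{ij}(f_u(x))$ has length $O(a)$ for all $i\neq j$. The same is then true of
\begin{multline*}
e_{12}\big(f_u(x_1)f_v(x_2)f_w(x_3)\big)\\
=\big[[e_{12}(f_u(x_1)),e_{23}(f_v(x_2))],e_{32}(f_w(x_3))\big].
\end{multline*}
The products $q_i(x_1)q_j(x_2)q_l(x_3)$ are linearly independent, so we may take
$$
\iota(z)=e_{12}\Big(\sum_{i,j,l}z_{ijl}\,q_i(x_1)q_j(x_2)q_l(x_3)\Big).\qedhere
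$$
\end{proof}

\begin{proof} (of Theorem \ref{thm:main})
Suppose that $G$ coarsely embeds into a CAT(0) cube complex. By Proposition \ref{prop:hamming}, there is a uniformly proper map $\Theta:G\to Q(I)$ which is $K$-Lipschitz for some $K$. Given $a\in\N$, let $\iota$ be as in Proposition \ref{prop:words}, and put $F=\Theta\circ\iota$.

The distance from $\iota(z)$ to $\iota(z')$ is the word length of $\iota(z'-z)$. So $F$ has $\nu_a$-stretch at most $KCa$. Since $\iota$ is injective and balls in $G$ are finite, $F$ is also uniformly proper. By Proposition \ref{prop:spread} and Theorem \ref{thm:stretch}, with $n=a^3$ and $\alpha=\frac35$, we get
$$
KCa\geq\kappa\,a^{6/5}
$$
for all large $a$. The constants $K$, $C$ and $\kappa$ do not depend on $a$, so this is a contradiction.
\end{proof}

\begin{proof} (of Corollary \ref{cor:main})
Countable linear groups coarsely embed into Hilbert space by \cite{GHW}, and they have finite decomposition complexity by \cite{GTY}.

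A restricted product of pointed trees is a median graph, which gives (1). An orbit map of a metrically proper isometric action of a finitely generated group is a coarse embedding, which gives (2). The groups listed there have such actions on CAT(0) cube complexes by \cite{Fa} and \cite{CSV}.

For (3), suppose that every edge is cut by at most $N$ of the partitions. Let $I$ be the set of pairs $(j,P)$ with $P\in\cP_j$. For $g\in G$, let $\Theta(g)$ be the indicator function of the set of pairs $(j,P)$ such that $P$ separates $g$ from the identity. Then
$$
\|\Theta(g)-\Theta(g')\|_1=2\,\#\{j:\cP_j\text{ separates }g\text{ from }g'\}.
$$
The right side is at most $2Nd(g,g')$, so $\Theta$ takes values in $Q(I)$ and is Lipschitz. The right side is at least $2j$ as soon as $d(g,g')$ exceeds the diameters of all members of $\cP_1,\dots,\cP_j$. So $\Theta$ is a coarse embedding, contrary to Theorem \ref{thm:main}.
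\end{proof}

\begin{rem}
Theorem \ref{thm:main} passes to every finitely generated group that contains one of the groups $G$. In particular it holds for $\SL_m(\Z[x_1,\dots,x_d])$ whenever $m\geq3$ and $d\geq3$. For $d=0$ the group has finite asymptotic dimension, so it does embed. Our argument does not decide the cases $d=1$ and $d=2$. With two variables the upper bound for the stretch is $O(n^{1/2})$, which is compatible with Theorem \ref{thm:stretch}. We also do not know whether there is a finitely generated metabelian example.
\end{rem}

\end{document}
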